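\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem*{problem*}{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Talagrand's inequality and Coulomb gases]{Talagrand's inequality, Coulomb gases and plurisubharmonic paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the eigenvalues of a complex Ginibre matrix of any size, viewed as an unordered configuration, satisfy Talagrand's quadratic transport inequality with the Gaussian constant, which is optimal. The same holds for planar Coulomb gases at inverse temperature $\beta\le2$ in a radial, uniformly subharmonic potential. These laws are far from log-concave. The result comes from a general theorem in which convexity is replaced by plurisubharmonicity and circular symmetry. We deduce (1) optimal Gaussian concentration for all symmetric Lipschitz observables and (2) the optimal quadratic transport inequality for the logarithmic energy in the plane, which contains the free Talagrand inequality of Biane-Voiculescu. The recent Poincar\'e inequality of Chafa\"\i{} and Suzuki is the linearization of the main result. A version on the two-sphere is also given.
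\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $\mu$ be the Gaussian probability measure on a Euclidean space with density proportional to $e^{-\rho|x|^2}$. Talagrand \cite{ta} proved that
\begin{equation}\label{eq:T2}
\rho\,W_2(\nu,\mu)^2\le H(\nu|\mu)
\end{equation}
for every probability measure $\nu$, where $W_2$ is the quadratic Wasserstein distance and $H$ is the relative entropy. For a general measure $\mu$, this inequality is equivalent to dimension-free Gaussian concentration \cite{go}. It implies the Poincar\'e inequality and follows from the logarithmic Sobolev inequality. It holds for $\mu=e^{-\Phi}dx$ whenever $\Phi-\rho|x|^2$ is convex \cite{o-v,b-l}.

The eigenvalues of a Gaussian Hermitian matrix inherit \eqref{eq:T2} for two separate reasons. They are Lipschitz functions of the entries, and their joint density is uniformly log-concave once they are ordered (see \cite{c-l}). Letting the size of the matrix grow gives the free Talagrand inequality of Biane-Voiculescu \cite{b-v,h-p-u}.

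Neither reason applies to the \emph{Ginibre ensemble}, the spectrum of an $N\times N$ matrix with independent complex Gaussian entries of variance $1/N$. Its density is proportional to
\[
\prod_{i<j}|z_i-z_j|^2\,e^{-N\sum_i|z_i|^2}.
\]
The spectrum of a non-normal matrix is not a Lipschitz function of the entries, and the Hessian of $-\log|z|$ is unbounded from below. Which Gaussian inequalities survive is a question that goes back to Chafa\"\i-Hardy-Ma\"\i da \cite{c-h-m} and Bolley-Chafa\"\i-Fontbona \cite{b-c-f}. The case of the Poincar\'e inequality was settled in 2026 by Chafa\"\i{} \cite{ch} and Suzuki \cite{su}. That inequality only gives exponential tails, and the question of Gaussian tails remained. We formulate it as follows.

\begin{problem*}
Does the unordered Ginibre ensemble satisfy \eqref{eq:T2} with $\rho$ of order $N$? Can one take the Gaussian value $\rho=N$?
\end{problem*}

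\subsection{The present paper}

We answer both questions affirmatively. The method comes from Berman's work \cite{be} on Toeplitz determinants and the Moser-Trudinger-Onofri inequality. There one joins a given weight to a reference weight by a geodesic, or more generally by a plurisubharmonic (psh) path. By a theorem of Berndtsson, the logarithm of the partition function is concave along such a path. A global inequality then follows from a bound on the one-sided derivative at the reference weight.

We use this argument on the configuration space of all the particles. The path is an explicit envelope of geodesics which ends, in a limit, at an infimum convolution. Berndtsson's theorem requires circular symmetry of the test function, and a tensor power argument removes this requirement with no loss in the constant.

\subsection{Setup and statement of the main results}

Write $d\lambda$ for Lebesgue measure and set
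\[
W_2(\nu,\mu)^2:=\inf_\pi\int|x-y|^2d\pi,\qquad H(\nu|\mu):=\int\log\frac{d\nu}{d\mu}\,d\nu,
\]
where $\pi$ ranges over the couplings of $\nu$ and $\mu$. We put $H=\infty$ unless $\nu\ll\mu$. Let $\Delta_N(z):=\prod_{i<j}(z_i-z_j)$. The \emph{planar Coulomb gas} with inverse temperature $\beta$ and potential $\rho V$, where $\rho>0$, is the probability measure
\begin{equation}\label{eq:gas}
\PP:=\frac1Z\,|\Delta_N(z)|^\beta\,e^{-\rho\sum_iV(z_i)}\,d\lambda
\end{equation}
on $\C^N$. We call $V:\C\to\R$ \emph{admissible} if it is continuous and radial and $V-|z|^2$ is subharmonic. Such a $V$ need not be convex. It satisfies $V\ge V(0)+|z|^2$, so $Z<\infty$ when $\beta\ge0$. The Ginibre ensemble is the case $\beta=2$, $\rho=N$, $V=|z|^2$. A function or measure on $\C^N$ is \emph{symmetric} if it is invariant under permutations of the coordinates.

\begin{thm}\label{thm:gas}
Let $V$ be admissible, $\rho>0$, $N\ge1$ and $0\le\beta\le2$. Then
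\[
\rho\,W_2(\nu,\PP)^2\le H(\nu|\PP)
\]
for every symmetric probability measure $\nu$ on $\C^N$. If $V=|z|^2$, equality holds when $\nu$ is obtained from $\PP$ by translating all particles by the same vector. In the attractive case $\beta<0$, the inequality holds for all $\nu$, symmetric or not, provided that $Z<\infty$.
\end{thm}

This is a special case of a statement about psh weights. A function on $\C^n$ is \emph{circled} if it is invariant under $z\mapsto e^{i\theta}z$ for all real $\theta$. Let $G$ be a closed subgroup of $U(n)$, and let $J\neq0$ be a homogeneous holomorphic polynomial such that $J\circ g=\chi(g)J$ for a character $\chi$ of $G$. The pair $(G,J)$ is \emph{minimal} if every polynomial of degree at most $\deg J$ which transforms according to $\chi$ is a constant multiple of $J$.

\begin{thm}\label{thm:main}
Let $(G,J)$ be a minimal pair and let $\rho>0$. Let $\Psi$ be a circled, $G$-invariant psh function on $\C^n$ such that
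\[
\mu:=\frac1Z\,|J|^2e^{-\Psi-\rho|z|^2}d\lambda
\]
is a probability measure for some finite $Z$. Then \eqref{eq:T2} holds for every $G$-invariant probability measure $\nu$.
\end{thm}

For the trivial group and $J=1$, this says that a circled probability measure $e^{-\Phi}d\lambda$ satisfies Talagrand's inequality as soon as $\Phi-\rho|z|^2$ is psh. An example is the weight $\exp(-|A|^2-|B|^2-c|AB-BA|^2)$ on pairs of complex matrices, with Hilbert-Schmidt norms and any $c\ge0$.

On the sphere the potential needs no symmetry. Let $S^2\subset\R^3$ be the unit sphere, with area measure $d\sigma$ and Laplacian $\Delta_{S^2}$. Define $W_2$ on $(S^2)^N$ by the Riemannian product distance.

\begin{thm}\label{thm:sphere}
Let $0\le\beta\le2$, and let $U\in C^2(S^2)$ satisfy $\Delta_{S^2}U\ge-a$. Assume that $\kappa:=2+\beta(N-1)/2-a$ is positive. Then the probability measure $\PP$ proportional to $\prod_{i<j}|x_i-x_j|^\beta e^{-\sum_iU(x_i)}d\sigma^{\otimes N}$ satisfies
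\[
\frac\kappa4\,W_2(\nu,\PP)^2\le H(\nu|\PP)
\]
for every symmetric probability measure $\nu$ on $(S^2)^N$.
\end{thm}

\subsection{Applications to concentration of measure}

Let $\delta_N:=N^{-1}\sum_i\delta_{z_i}$ be the empirical measure.

\begin{cor}\label{cor:conc}
Let $\PP$ be as in Theorem \ref{thm:gas} and let $F$ be a symmetric $L$-Lipschitz function on $\C^N$. Then, for $s\in\R$ and $r\ge0$,
\begin{equation}\label{eq:subgauss}
\E e^{s(F-\E F)}\le e^{s^2L^2/(4\rho)},\qquad\PP(F\ge\E F+r)\le e^{-\rho r^2/L^2},
\end{equation}
and
\begin{equation}\label{eq:poincare}
\Var F\le\frac1{2\rho}\,\E|\nabla F|^2.
\end{equation}
In particular, for the Ginibre ensemble, $1\le p\le2$ and any probability measure $\mu$ on $\C$ with finite second moment,
\begin{equation}\label{eq:wass}
\PP\bigl(|W_p(\delta_N,\mu)-\E W_p(\delta_N,\mu)|\ge r\bigr)\le2e^{-N^2r^2}.
\end{equation}
\end{cor}

Thus the Ginibre spectrum concentrates as if it were a $1$-Lipschitz function of the matrix. For $V=|z|^2$ and $F=\re\sum_iz_i$, both \eqref{eq:poincare} and the first inequality in \eqref{eq:subgauss} are equalities.

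\subsection{Application to the logarithmic energy}

For a probability measure $\mu$ on $\C$ set
\[
E_V(\mu):=\iint\Bigl(-\log|z-w|+\tfrac12V(z)+\tfrac12V(w)\Bigr)d\mu(z)d\mu(w).
\]
Its unique minimizer is the equilibrium measure $\mu_V$. For $V=|z|^2$ this is the circular law $\mu_\circ$, the uniform measure on the unit disc, and the minimum equals $3/4$.

\begin{thm}\label{thm:energy}
If $V$ is admissible, then every probability measure $\mu$ on $\C$ satisfies
\begin{equation}\label{eq:energy}
W_2(\mu,\mu_V)^2\le E_V(\mu)-E_V(\mu_V).
\end{equation}
For $V=|z|^2$, equality holds when $\mu$ is the image of $\mu_\circ$ under $z\mapsto z+\overline{h(z)}$, where $h$ is holomorphic with $|h'|<1$ near the closed unit disc.
\end{thm}

The extremals thus form an infinite-dimensional family, which includes the elliptic laws. For $V=|z|^2$ and $\mu$ supported on the real line, \eqref{eq:energy} is exactly the inequality of Biane-Voiculescu (Section \ref{sub:free}).

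\subsection{Further relations to previous results}

The closest results are those of Chafa\"\i{} \cite{ch} and Suzuki \cite{su}, who proved \eqref{eq:poincare} for the Ginibre ensemble. Chafa\"\i{} also treats some non-quadratic potentials. His proof combines multiplication by $\Delta_N$, a $\bar\partial$-estimate and rotation invariance, and all three appear here. Uniform spectral gaps and logarithmic Sobolev inequalities in the mean field regime, where $\beta$ is of order $1/N$, are studied in \cite{b-m,ro}. For $\beta\le2$, Boursier-Lebl\'e \cite{bo-le} obtain concentration estimates, exponential decay of correlations and an infinite-volume limit. To our knowledge, a quadratic transport inequality with the right order in $N$ was not known for any fixed $\beta>0$.

Chafa\"\i-Hardy-Ma\"\i da \cite{c-h-m} proved an analogue of \eqref{eq:energy} for $W_1$, with a constant depending on $V$, for general potentials and in every dimension $d\geq2$. Their deviation bounds hold for all $\beta$, but contain a factor $e^{O(N\log N)}$. For \emph{linear} statistics, sub-Gaussian bounds in terms of the Dirichlet norm are due to Berman. They hold without an error term for the spherical ensemble \cite{be}, and with one for planar gases with $\beta\le2$ \cite{be2}. Those bounds are better than \eqref{eq:subgauss} for test functions with small support, while \eqref{eq:subgauss} applies to non-linear observables.

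The convexity theorem we use is Berndtsson's \cite{bern1,bern2}. Its application to circled objects in convex geometry is due to Cordero-Erausquin \cite{co}. The use of infimum convolutions goes back to Maurey \cite{ma} and Bobkov-G\"otze \cite{b-g}. Our first step is a complex counterpart of Bobkov-Ledoux's derivation of \eqref{eq:T2} from the Pr\'ekopa-Leindler inequality \cite{b-l}. Our use of tensor powers was suggested by Gozlan's theorem \cite{go}. The passage from Theorem \ref{thm:gas} to Theorem \ref{thm:energy} follows the method of Hiai-Petz-Ueda \cite{h-p-u}.

\subsection{Outline of the proofs of the main results}

By duality, \eqref{eq:T2} follows from
\begin{equation}\label{eq:dual}
\log\int e^{Qf}d\mu\le\int f\,d\mu,\qquad Qf(z):=\inf_y\bigl\{f(y)+\rho|z-y|^2\bigr\}.
\end{equation}
For each point $y$, contraction towards $y$ defines a geodesic of weights starting at $\rho|z|^2$. We subtract $tf(y)$ from this geodesic and take the upper envelope over $y$. The result is a psh path with initial velocity at least $-f$. If the contractions are fast, then at time one it is close to $\rho|z|^2-Qf$. Berndtsson's theorem gives \eqref{eq:dual} for circled $f$.

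For general $f$ we take $m$ independent copies of $\mu$ and maximize $\sum_jf(e^{i\theta}z^j)$ over the single angle $\theta$. This produces a circled function and increases the mean by only $o(m)$. Letting $m\to\infty$ gives \eqref{eq:dual}.

\subsection*{Organization}

Section 2 contains the preliminaries and the construction of the path. Section 3 proves the results for finitely many particles and examines their assumptions. Section 4 treats the limit $N\to\infty$ and the logarithmic Sobolev inequality, which we leave open for finite $N$. The appendix proves the form of Berndtsson's theorem that we need.

\section{Preliminaries: paths and functionals}

\subsection{Duality}

Note that $Q$ is increasing, commutes with the action of $U(n)$, and satisfies $\inf f\le Qf\le f$.

\begin{lem}\label{lem:dual}
Let $G$ be a closed subgroup of $U(n)$ and $\mu$ a $G$-invariant probability measure. If \eqref{eq:dual} holds for all bounded, Lipschitz, $G$-invariant $f$, then \eqref{eq:T2} holds for all $G$-invariant $\nu$.
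\end{lem}

\begin{proof}
By Kantorovich duality \cite[Chapter 5]{vi},
\[
\rho\,W_2(\nu,\mu)^2=\sup_f\Bigl(\int Qf\,d\nu-\int f\,d\mu\Bigr),
\]
where $f$ ranges over the bounded Lipschitz functions. Let $\bar f$ be the average of $f$ over $G$. Then $Q\bar f$ dominates the average of $Qf$. Since both measures are invariant, the supremum may be restricted to invariant $f$. For such $f$, the entropy inequality and \eqref{eq:dual} give
\[
\int Qf\,d\nu\le H(\nu|\mu)+\log\int e^{Qf}d\mu\le H(\nu|\mu)+\int f\,d\mu.\qedhere
\]
\end{proof}

The same proof applies on $(S^2)^N$ with the group of permutations.

\subsection{Psh paths and the functional $\mathcal L$}

\begin{defn}
A family $(\psi_t)_{t>0}$ of functions on $\C^n$ is a \emph{psh path} if $(\tau,z)\mapsto\psi_{\re\tau}(z)$ is psh on $\{\re\tau>0\}\times\C^n$. It is a \emph{geodesic} if this function also solves the homogeneous complex Monge-Amp\`ere equation.
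\end{defn}

Let $K$ be a closed subgroup of $U(n)$, and let $J\ne0$ be a homogeneous polynomial transforming according to a character $\chi$ of $K$. We call $(K,J)$ \emph{rigid} if every polynomial transforming according to $\chi$, whatever its degree, is a constant multiple of $J$. If $(G,J)$ is minimal and $K$ is generated by $G$ and the scalars $e^{i\theta}$, then $(K,J)$ is rigid, because the scalars determine the degree. Set
\[
\mathcal L(\psi):=-\log\int_{\C^n}|J|^2e^{-\psi}d\lambda.
\]

\begin{prop}[Berndtsson]\label{prop:convex}
Let $(K,J)$ be rigid, and let $\psi_t$ be a psh path of $K$-invariant functions such that $\mathcal L(\psi_t)$ is finite for all $t>0$. Then $t\mapsto\mathcal L(\psi_t)$ is convex.
\end{prop}

A proof is given in the appendix.

\subsection{An envelope of geodesics}

Given a bounded continuous function $f$ on $\C^n$ and a number $A>0$, define
\begin{equation}\label{eq:gt}
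g_t(z):=\inf_{y\in\C^n}\bigl\{tf(y)+\rho(1-e^{-At})|z-y|^2\bigr\},\qquad t>0.
\end{equation}

\begin{lem}\label{lem:path}
The family $\rho|z|^2-g_t$ is a continuous psh path, invariant under every unitary map that preserves $f$. Moreover,
\begin{equation}\label{eq:bounds}
-t\|f\|_\infty\le g_t\le tf,\qquad g_1\ge Qf-2e^{-A}\|f\|_\infty.
\end{equation}
\end{lem}

\begin{proof}
The invariance and the lower bound on $g_t$ are clear. The upper bound follows by taking $y=z$. Hence the infimum may be restricted to those $y$ with $\rho(1-e^{-At})|z-y|^2\le2t\|f\|_\infty$. It follows that $g_t(z)$ is locally Lipschitz in $(t,z)$.

With $t=\re\tau$, expanding the square gives
\[
\rho|z|^2-g_t(z)=\sup_y\Bigl\{\rho\bigl|e^{-A\tau/2}(z-y)\bigr|^2+2\rho\re\langle z,y\rangle-\rho|y|^2-f(y)\re\tau\Bigr\}.
\]
For fixed $y$, the first term is the squared norm of a holomorphic map from $\C^{1+n}$ to $\C^n$, and the remaining terms are pluriharmonic. So each expression in braces is psh, and is in fact a geodesic. Their supremum is continuous, hence psh.

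Finally, write $f=(1-e^{-A})f+e^{-A}f$ in \eqref{eq:gt}. This gives
\[
g_1\ge(1-e^{-A})Qf-e^{-A}\|f\|_\infty\ge Qf-2e^{-A}\|f\|_\infty.\qedhere
\]
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:main}

By Lemma \ref{lem:dual}, it suffices to prove \eqref{eq:dual} for bounded, Lipschitz, $G$-invariant $f$.

\smallskip
\emph{Step 1: \eqref{eq:dual} holds if $f$ is bounded, continuous, $G$-invariant and circled.}
Let $K$ be generated by $G$ and the scalars $e^{i\theta}$. By Lemma \ref{lem:path},
\[
\psi_t:=\Psi+\rho|z|^2-g_t
\]
is a $K$-invariant psh path. Since $g_t$ is bounded, $\mathcal L(\psi_t)$ is finite. Proposition \ref{prop:convex} shows that
\[
\Lambda(t):=\log\int e^{g_t}d\mu=-\mathcal L(\psi_t)-\log Z
\]
is concave for $t>0$. By \eqref{eq:bounds}, $\Lambda(t)\to0$ as $t\to0$. Therefore, for $0<t<1$,
\begin{equation}\label{eq:tangent}
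\Lambda(1)\le\frac{\Lambda(t)}t\le\frac1t\log\int e^{tf}d\mu.
\end{equation}
The right side tends to $\int f\,d\mu$ as $t\to0$. Using the last bound in \eqref{eq:bounds}, we get
\[
\log\int e^{Qf}d\mu\le\int f\,d\mu+2e^{-A}\|f\|_\infty.
\]
Now let $A\to\infty$.

\smallskip
\emph{Step 2: the assumptions of the theorem hold for $\mu^{\otimes m}$.}
Write a point of $(\C^n)^m$ as $(z^1,\dots,z^m)$. The function $\sum_j\Psi(z^j)$ is psh, circled and $G^m$-invariant. It remains to check that $(G^m,J_m)$ is minimal, where $J_m:=\prod_jJ(z^j)$.

Put $d=\deg J$. Let $P$ be a polynomial of degree at most $md$ that transforms like $J_m$. Each multihomogeneous component of $P$ transforms in the same way. A non-zero component has degree at least $d$ in each $z^j$, as one sees by freezing the other variables and using the minimality of $(G,J)$. Hence all these degrees equal $d$. By minimality again, $P/J_m$ is independent of each $z^j$, so it is constant.

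\smallskip
\emph{Step 3: removal of the circular symmetry of $f$.}
Let $f$ be bounded, $L$-Lipschitz and $G$-invariant. Define
\[
f_m(z^1,\dots,z^m):=\max_{\theta\in\R}S_\theta,\qquad S_\theta:=\sum_{j=1}^mf(e^{i\theta}z^j).
\]
This function is bounded, continuous, circled and $G^m$-invariant. Since $f_m\ge S_0$, we have $Qf_m\ge\sum_jQf(z^j)$. Steps 1 and 2 give
\begin{equation}\label{eq:tensor}
m\log\int e^{Qf}d\mu\le\log\int e^{Qf_m}d\mu^{\otimes m}\le\int f_m\,d\mu^{\otimes m}.
\end{equation}

To bound the right side, fix an integer $l\geq1$ and let $\theta_r=2\pi r/l$ for $1\le r\le l$. Every angle is within $\pi/l$ of some $\theta_r$ modulo $2\pi$, so
\[
f_m\le\max_rS_{\theta_r}+\sum_j\eta_l(z^j),\qquad\eta_l(z):=\min\{2\|f\|_\infty,\pi L|z|/l\}.
\]
The measure $\mu$ is invariant under multiplication by $e^{i\theta}$. Thus each $S_{\theta_r}$ has mean $m\int f\,d\mu$ and variance at most $m\|f\|_\infty^2$. Bounding the largest deviation from the mean by the sum of the $l$ absolute deviations, we obtain
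\[
\frac1m\int f_m\,d\mu^{\otimes m}\le\int f\,d\mu+\frac{l\|f\|_\infty}{\sqrt m}+\int\eta_l\,d\mu.
\]
Insert this in \eqref{eq:tensor}, let $m\to\infty$, and then let $l\to\infty$. The last term tends to zero by dominated convergence, and \eqref{eq:dual} follows. \qed

\subsection{Proof of Theorem \ref{thm:gas}}

Let $G=S_N$ act by permutations and let $J=\Delta_N$. Every antisymmetric polynomial is divisible by $\Delta_N$, so this pair is minimal. The function
\[
\Psi:=(2-\beta)\log|\Delta_N|+\rho\sum_i\bigl(V(z_i)-|z_i|^2\bigr)
\]
is symmetric and circled. It is psh because $\beta\le2$ and $V$ is admissible. The corresponding measure is $\PP$, so Theorem \ref{thm:main} applies. If $\beta<0$, take instead the trivial group and $J=1$, and replace $2-\beta$ by $-\beta$.

Now let $V=|z|^2$, and let $\nu$ be the translate of $\PP$ by $b=(a,\dots,a)$. This translation preserves $\Delta_N$, so
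\[
\log\frac{d\nu}{d\PP}=2\rho\re\langle z,b\rangle-\rho|b|^2.
\]
The means of $\PP$ and $\nu$ are $0$ and $b$. Hence $H(\nu|\PP)=\rho|b|^2=\rho W_2(\nu,\PP)^2$. \qed

\subsection{Proof of Theorem \ref{thm:sphere}}

We replace the contractions by M\"obius maps. Identify $S^2$ with the projective line, and write $x=[v]$ for $v\in\C^2\setminus\{0\}$. If $y=[w]$ and $d$ is the geodesic distance, then
\[
\frac{|\det(v,w)|}{|v||w|}=\sin\frac{d(x,y)}2=\frac{|x-y|}2,\qquad|\langle v,w\rangle|^2+|\det(v,w)|^2=|v|^2|w|^2.
\]
On $(\C^2)^N$ let $J:=\prod_{i<j}\det(v_i,v_j)$. Let $K$ be generated by the permutations and by the rotations $v_i\mapsto e^{i\theta}v_i$ of the separate factors. A polynomial transforming like $J$ is antisymmetric and homogeneous of degree $N-1$ in each $v_i$. Such polynomials form the top exterior power of the $N$-dimensional space of binary forms of degree $N-1$. Hence $(K,J)$ is rigid.

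Fix $0<\kappa'<\kappa$, $A>0$ and a continuous symmetric function $f$ on $(S^2)^N$. Set
\begin{gather*}
c_t(x,y):=-\log\Bigl(1-(1-e^{-At})\sin^2\frac{d(x,y)}2\Bigr),\\
g_t(x_1,\dots,x_N):=\min_{y\in(S^2)^N}\Bigl\{tf(y)+\kappa'\sum_ic_t(x_i,y_i)\Bigr\}.
\end{gather*}
Then $g_t$ is jointly continuous and symmetric, and $-t\|f\|_\infty\le g_t\le tf$. With $x_i=[v_i]$ and $t=\re\tau$, the function $\kappa'\sum_i\log|v_i|^2-g_t$ is the maximum, over unit vectors $w_1,\dots,w_N$, of
\[
\kappa'\sum_i\log\Bigl(|\langle v_i,w_i\rangle|^2+\bigl|e^{-A\tau/2}\det(v_i,w_i)\bigr|^2\Bigr)-f([w_1],\dots,[w_N])\re\tau.
\]
Each of these is psh, and their maximum is upper semicontinuous, so it is a psh path. The assumption $\Delta_{S^2}U\ge-a$ says that $U([v])+a\log|v|^2$ is psh on $\C^2$. Thus
\[
\psi_t:=(2-\beta)\log|J|+\sum_i\bigl(|v_i|^2+U(x_i)+(a+\kappa')\log|v_i|^2\bigr)-g_t
\]
is a $K$-invariant psh path. Polar coordinates in each $v_i$ give
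\[
\int|J|^2e^{-\psi_t}d\lambda=C\Bigl(\int_0^\infty r^{2(\kappa-\kappa')-1}e^{-r^2}dr\Bigr)^N\int e^{g_t}d\PP,
\]
where $C$ is independent of $t$. The radial integral is finite, so Proposition \ref{prop:convex} applies. The argument for \eqref{eq:tangent} now yields $\log\int e^{g_1}d\PP\le\int f\,d\PP$.

As $A\to\infty$, the function $c_1$ increases to $-\log\cos^2(d/2)\ge d^2/4$. By Dini's theorem, $\min\{c_1,d^2/4\}$ tends to $d^2/4$ uniformly. We obtain \eqref{eq:dual} on $(S^2)^N$ with $\rho=\kappa'/4$. Apply Lemma \ref{lem:dual} and let $\kappa'\to\kappa$. \qed

\subsection{Proof of Corollary \ref{cor:conc}}

The proof of Theorem \ref{thm:gas} gives \eqref{eq:dual} for $\PP$ and all bounded, Lipschitz, symmetric $f$. If $F$ is bounded, apply it to $f=sF$ and use
\[
Q(sF)\ge sF+\inf_{r\ge0}(\rho r^2-|s|Lr)=sF-\frac{s^2L^2}{4\rho}.
\]
This proves the first inequality in \eqref{eq:subgauss}. It extends to unbounded $F$ by truncation and Fatou's lemma. The second follows from Markov's inequality with $s=2\rho r/L^2$.

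If $F$ is smooth with compact support, then $Q(sF)=sF-s^2|\nabla F|^2/(4\rho)+O(s^3)$ uniformly. The terms of order $s^2$ in \eqref{eq:dual} give \eqref{eq:poincare}, which extends to Lipschitz $F$ by approximation.

Finally, for $1\le p\le2$, the $W_p$-distance between the empirical measures of $z$ and $z'$ is at most $N^{-1/2}|z-z'|$. So \eqref{eq:wass} follows from \eqref{eq:subgauss} with $L=N^{-1/2}$ and $\rho=N$. \qed

\subsection{The role of the assumptions}\label{sub:assumptions}

\subsubsection*{Circular symmetry}
The function $\Phi=|z|^2-c\re z^2$ on $\C$ has the same complex Hessian for all $0\le c<1$. The variance of the associated probability measure is unbounded as $c\to1$. So the weight in Theorem \ref{thm:main} cannot be an arbitrary psh function.

\subsubsection*{Permutation symmetry and temperature}
Take $N=2$, $\rho=1$ and $V=|z|^2$. Write $(z_1-z_2)/\sqrt2=re^{i\theta}$. The angle $\theta$ is uniform and independent of $r$, and $\E r^2=1+\beta/2$. For an integer $l\ge1$, the Lipschitz function $F=r\cos l\theta$ satisfies
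\[
\frac{\E|\nabla F|^2}{\Var F}=\frac{1+l^2}{1+\beta/2}.
\]
It therefore violates \eqref{eq:poincare} when $\beta>l^2-1$. The case $l=1$ shows that, for $\beta>0$, Theorem \ref{thm:gas} fails without the symmetry of $\nu$. For $l=2$ the function $F$ is symmetric, so the theorem fails for $\beta>3$. We do not know what happens for $2<\beta\le3$.

\subsubsection*{Theorem \ref{thm:main} has no logarithmic Sobolev version}
Let $\mu=Z^{-1}e^{-\Phi}d\lambda$ on $\C$, where $\Phi=|z|^2+M\log^+|z|^2$ and $M$ is large. Then $1\le Z\le\pi$, and \eqref{eq:T2} holds with $\rho=1$. Let $\nu=u^2d\lambda$, where $u$ is a fixed smooth bump function of $L^2$-norm one, translated by $\sqrt M$. On its support $\Phi=M\log M+O(M)$ and $|\nabla\Phi|^2=O(M)$. Hence $H(\nu|\mu)=M\log M+O(M)$, whereas the Fisher information
\[
I(\nu|\mu):=\int\Bigl|\nabla\log\frac{d\nu}{d\mu}\Bigr|^2d\nu=\int|2\nabla u+u\nabla\Phi|^2d\lambda
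\]
is $O(M)$. So no inequality $H\le CI$ holds uniformly over this class of measures.

\section{The large $N$ limit: logarithmic energy}

We use the following classical facts (see \cite[Chapter 2]{se} and \cite{c-g-z}). Let $V$ be continuous with $\liminf_{z\to\infty}V(z)/\log|z|^2>1$. Let $\PP_N$ be the gas \eqref{eq:gas} with $\beta=2$ and $\rho=N$. Denote its partition function by $Z_N$ and the law of $z_1$ by $\PP_N^{(1)}$. Then
\begin{equation}\label{eq:classical}
N^{-2}\log Z_N\to-E_V(\mu_V),\qquad\PP_N^{(1)}\to\mu_V\quad\text{weakly}.
\end{equation}
We write $\Sigma(\mu):=\iint\log|z-w|\,d\mu\,d\mu$ and $m_2(\mu):=\int|z|^2d\mu$.

\subsection{Proof of Theorem \ref{thm:energy}}

First suppose that $\mu$ has compact support and a bounded density $p$. Then
\[
H(\mu^{\otimes N}|\PP_N)=N\int p\log p\,d\lambda-N(N-1)\Sigma(\mu)+N^2\int V\,d\mu+\log Z_N.
\]
By \eqref{eq:classical}, $N^{-2}H(\mu^{\otimes N}|\PP_N)\to E_V(\mu)-E_V(\mu_V)$. A coupling of $\mu^{\otimes N}$ and $\PP_N$ induces a coupling of $\mu$ and $\PP_N^{(1)}$ in each coordinate. Together with Theorem \ref{thm:gas}, this gives
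\[
W_2(\mu,\PP_N^{(1)})^2\le N^{-1}W_2(\mu^{\otimes N},\PP_N)^2\le N^{-2}H(\mu^{\otimes N}|\PP_N).
\]
Since $W_2$ is weakly lower semicontinuous, \eqref{eq:energy} follows.

If $\mu$ only has compact support, convolve it with a radial approximate identity. By subharmonicity of $\log|z|$, this does not decrease $\Sigma$. The integrals of $V$ converge, so \eqref{eq:energy} passes to the limit. For general $\mu$, use its normalized restrictions to large discs. Their energies tend to $E_V(\mu)$ by monotone convergence, since the kernel defining $E_V$ is bounded from below.

We turn to the extremals. The map $T(z)=z+\overline{h(z)}$ is the gradient of $|z|^2/2+\re\int_0^zh$. The Hessian of this function has eigenvalues $1\pm|h'|>0$, so it is convex on the disc. Hence $T$ is an optimal transport from $\mu_\circ$ to $\mu:=T_*\mu_\circ$. Since $\int zh\,d\mu_\circ=0$, we have
\[
W_2(\mu,\mu_\circ)^2=\int|h|^2d\mu_\circ=m_2(\mu)-m_2(\mu_\circ).
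\]
It remains to show that $\Sigma(\mu)=\Sigma(\mu_\circ)$. For distinct $z,w$ in the disc and $|\zeta|=1$,
\[
\log|T(\zeta z)-T(\zeta w)|-\log|z-w|=\log\Bigl|1+\zeta\,\frac{h(\zeta z)-h(\zeta w)}{\bar z-\bar w}\Bigr|.
\]
As $|h'|<1$, the right side is harmonic in $\zeta$ on the closed disc, and it vanishes at $\zeta=0$. Its mean over the circle is therefore zero. Integrating against the rotation-invariant measure $\mu_\circ\otimes\mu_\circ$ proves the claim. \qed

\subsection{Comparison with the free Talagrand inequality}\label{sub:free}

Let $\mu$ be supported on $\R$ with $m_2(\mu)<\infty$, and let $\mu_{sc}$ be the semicircle law on $[-2,2]$. Under $\mu_\circ$, the variable $2\re z$ has law $\mu_{sc}$. Expanding the squares in the two transport costs gives
\[
W_2(\mu,\mu_\circ)^2=\tfrac12m_2(\mu)+\tfrac12W_2(\mu,\mu_{sc})^2.
\]
So for $V=|z|^2$, the inequality \eqref{eq:energy} becomes
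\[
\tfrac12W_2(\mu,\mu_{sc})^2\le\tfrac12m_2(\mu)-\Sigma(\mu)-\tfrac34,
\]
which is the inequality of \cite{b-v}.

\subsection{A conjecture}

By Section \ref{sub:assumptions}, plurisubharmonicity and circular symmetry cannot by themselves give a logarithmic Sobolev inequality. We nevertheless expect the following, which we have not proved.

\begin{conjecture}
The Ginibre ensemble satisfies $H(\nu|\PP)\le I(\nu|\PP)/(4N)$ for all symmetric $\nu$.
\end{conjecture}

As evidence, we prove the corresponding inequality for the logarithmic energy.

\begin{prop}
Let $V=|z|^2$, and let $\mu$ be a probability measure with compact support and bounded density. Set $C_\mu(z):=\int(z-w)^{-1}d\mu(w)$. Then
\[
E_V(\mu)-E_V(\mu_\circ)\le\int|\bar z-C_\mu(z)|^2d\mu(z).
\]
\end{prop}

\begin{proof}
Symmetrizing in $z$ and $w$ gives $\int zC_\mu\,d\mu=1/2$. The claim is thus equivalent to
\begin{equation}\label{eq:cauchy}
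\int|C_\mu|^2d\mu\ge\tfrac14-\Sigma(\mu).
\end{equation}
Let $\phi_0(z):=\int\log|z-w|^2d\mu(w)$ and $\phi:=\phi_0+\xi$. Here $\xi\ge0$ is smooth, vanishes near the support of $\mu$, and equals $\log|z|^2$ near infinity. Then $\partial\phi$ is bounded and continuous, and equals $C_\mu$ on the support of $\mu$. By Frostman's criterion, $\mu$ is the equilibrium measure of $\phi$, and $E_\phi(\mu)=\Sigma(\mu)$.

Let $p_0,\dots,p_{N-1}$ be the monic orthogonal polynomials for $e^{-N\phi}d\lambda$, with squared norms $h_j$. For the gas with potential $\phi$,
\[
Z_N=N!\prod_{j<N}h_j,\qquad\PP_N^{(1)}=\frac1N\sum_{j<N}\frac{|p_j|^2}{h_j}e^{-N\phi}d\lambda.
\]
Integration by parts gives
\[
jh_{j-1}=\int p_j'\,\overline{p_{j-1}}\,e^{-N\phi}d\lambda=N\int\partial\phi\,p_j\,\overline{p_{j-1}}\,e^{-N\phi}d\lambda.
\]
Apply Cauchy-Schwarz, then $x\ge1+\log x$ with $x=jh_{j-1}/(Nh_j)$, and sum by parts:
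\begin{align*}
\int|\partial\phi|^2d\PP_N^{(1)}&\ge\frac1N\sum_{j=1}^{N-1}\frac{j^2h_{j-1}}{N^2h_j}\\
&\ge\frac1N\sum_{j=1}^{N-1}\frac jN\Bigl(1+\log\frac jN\Bigr)+\frac1{N^2}\sum_{j<N}\log h_j-\frac1N\log h_{N-1}.
\end{align*}
By \eqref{eq:classical}, the left side tends to $\int|C_\mu|^2d\mu$. The first two terms on the right tend to $1/4$ and $-\Sigma(\mu)$.

For the last term, choose monic polynomials $q_N$ of degree $N-1$ whose zeros lie in the support of $\mu$ and equidistribute according to $\mu$. Since $\phi_0$ is continuous, Hartogs' lemma gives $(N-1)^{-1}\log|q_N|^2\le\phi_0+o(1)$ uniformly on compact sets. The maximum principle extends this bound to a neighbourhood of infinity. Hence
\[
h_{N-1}\le\int|q_N|^2e^{-N\phi}d\lambda\le e^{o(N)}\int e^{-\phi}d\lambda,
\]
and \eqref{eq:cauchy} follows.
\end{proof}

\section{Appendix: proof of Proposition \ref{prop:convex}}

The argument is Berndtsson's \cite{bern2}; compare \cite{co} and the appendix of \cite{be}. We use H\"ormander's estimate in the following form \cite[Chapter VIII, Theorem 6.1]{de}. Let $B$ be a ball and let $\psi$ be smooth and strictly psh near $\bar B$. If $\alpha\in C^\infty(\bar B)$ is orthogonal to the holomorphic functions in $L^2(B,e^{-\psi})$, then
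\begin{equation}\label{eq:hormander}
\int_B|\alpha|^2e^{-\psi}d\lambda\le\int_B|\bar\partial\alpha|_\psi^2\,e^{-\psi}d\lambda.
\end{equation}
Here $|\cdot|_\psi$ is the norm defined by the inverse of the matrix $(\partial^2\psi/\partial z_j\partial\bar z_k)$.

First assume that the path is smooth and strictly psh. Let $B$ be a ball centered at the origin, and set $\mathcal L_B(t):=-\log\int_B|J|^2e^{-\psi_t}d\lambda$. Dots denote derivatives in $t$. Differentiating twice gives
\[
\mathcal L_B''(t)=\E_t\ddot\psi_t-\Var_t\dot\psi_t,
\]
where $\E_t$ and $\Var_t$ refer to the probability measure on $B$ proportional to $|J|^2e^{-\psi_t}d\lambda$.

The function $\alpha:=(\dot\psi_t-\E_t\dot\psi_t)J$ transforms under $K$ according to $\chi$. So does its orthogonal projection onto the holomorphic functions, because $K$ preserves both $B$ and $\psi_t$. Applying rigidity to the homogeneous terms of its Taylor series shows that this projection is a multiple of $J$. But $\alpha$ is orthogonal to $J$, so the projection vanishes. Since $\bar\partial\alpha=J\bar\partial\dot\psi_t$, the estimate \eqref{eq:hormander} gives
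\[
\mathcal L_B''(t)\ge\E_t\bigl(\ddot\psi_t-|\bar\partial\dot\psi_t|^2_{\psi_t}\bigr).
\]
The expression in parentheses is four times the Schur complement of the $z$-block in the complex Hessian of $\psi_{\re\tau}(z)$. It is non-negative, so $\mathcal L_B$ is convex.

For a general path, convolve $\psi_{\re\tau}(z)$ with a radial mollifier of radius $\epsilon$ in $\C^{1+n}$ and add $\epsilon((\re\tau)^2+|z|^2)$. This gives smooth, strictly psh, $K$-invariant paths on $t>\epsilon$, which decrease pointwise to $\psi_t$ as $\epsilon$ decreases to zero. By monotone convergence, $\mathcal L_B$ is a pointwise limit of convex functions. Letting $B$ increase to $\C^n$ completes the proof. \qed

\end{document}
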